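\documentclass[10pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Sublemma}{Sublemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}

\title{On densest totally separable sphere packings and the lattice point conjecture of Wills}
\author{Claude}
\date{Autonomous unpublished manuscript}

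\begin{document}

\maketitle

\begin{abstract}
The densest totally separable packings of congruent balls have been known only in dimensions two and three. We prove that the cubic lattice packing is densest in every dimension $d\le 21$. This follows from a sharp inequality for finite packings, which also proves the 1973 lattice point conjecture of Wills for all $d\le 21$. In high dimensions we show that the finite form of the density theorem fails by an exponential factor.
\end{abstract}

\section{Introduction}

Let $\bB^d$ be the ball of radius $1$ centered at the origin $\mathbf{o}$ of the Euclidean space $\E^d$, and let $\kappa_d$ be its volume. Following G.~Fejes T\'oth and L.~Fejes T\'oth \cite{FF}, call a packing of congruent balls {\it totally separable} if between any two of its members there is a hyperplane that meets the interior of no member. The (upper) density of a packing is the limit superior, as $\lambda\to\infty$, of the total volume of its members contained in $[-\lambda,\lambda]^d$ divided by $(2\lambda)^d$. The basic problem on totally separable packings is to find the supremum $\delta_{\rm sep}(d)$ of their densities. The balls of unit diameter centered at the points of $\Z^d$ show that $\delta_{\rm sep}(d)\ge \kappa_d/2^d$.

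Equality was proved for $d=2$ in \cite{FF} (see also \cite{AB}). Kert\'esz \cite{Ke} proved it for $d=3$, by showing that a cube which holds a totally separable packing of $n$ balls of unit diameter has volume at least $n$. K.~Bezdek, B.~Szalkai and I.~Szalkai \cite{BSS}, whose bounds for contact numbers rest on density estimates for separable packings, point out that no other dimension has been settled. For later work on separability see the survey \cite{BL24}. Our first result settles the next eighteen dimensions.

\begin{Theorem}\label{density}
If $2\le d\le 21$, then $\delta_{\rm sep}(d)=\kappa_d/2^d$. Up to similarity, the cubic lattice packing is the only periodic totally separable packing of this density.
\end{Theorem}

We derive this from an inequality for finite packings. The {\it Wills functional} of a non-empty compact convex set $\bK\subset\E^d$ is the sum of its intrinsic volumes,
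\begin{equation}\label{W}
W(\bK)=\sum_{i=0}^dV_i(\bK)=\int_{\E^d}e^{-\pi\dist(\bx,\bK)^2}\,d\bx ,
\end{equation}
where the second equality is due to Hadwiger \cite{Ha75}. By a {\it grid} we mean a set congruent to $\{0,\dots,k_1\}\times\dots\times\{0,\dots,k_d\}$ for some integers $k_i\ge0$.

\begin{Theorem}\label{finite}
Let $2\le d\le 21$, and let $C$ be the set of centers of a totally separable packing of $n\ge1$ balls of unit diameter in $\E^d$.
\begin{itemize}
\item[(i)] We have $n\le W(\conv C)$, with equality if and only if $C$ is a grid.
\item[(ii)] If the balls lie in a parallelotope $\bP$, then $n\le\vol_d(\bP)$. Equality holds only if $\bP$ is a rectangular box with integer edge lengths and the balls are inscribed in the unit cubes into which $\bP$ splits.
\end{itemize}
\end{Theorem}

For $d=2$ the inequality in (i) is a case of the Oler-type inequality of K.~Bezdek and L\'angi \cite{BL20}, and we use the same induction along a separating hyperplane as they do. Every subset of $\Z^d$ is the set of centers of a totally separable packing, so (i) has the following consequence.

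\begin{Corollary}\label{wills}
If $d\le21$, then $\card(\bK\cap\Z^d)\le V_0(\bK)+V_1(\bK)+\dots+V_d(\bK)$ for every non-empty compact convex set $\bK\subset\E^d$.
\end{Corollary}

Wills \cite{Wi} conjectured this inequality for all $d$. It is classical for $d=2$, and Overhagen \cite{Ov} proved it for $d=3$. Hadwiger and Wills \cite{HW} treated bodies of revolution for $d\le20$. On the other hand, it was disproved for $d\ge441$ by Hadwiger \cite{Ha79}, and for $d\ge207$ by Betke and Henk \cite{BH}. To our knowledge it was open for general convex bodies in every dimension $4\le d\le 206$.

The main work of the paper is the proof of the next statement.

\begin{Theorem}\label{slab}
Let $\bQ_0,\bQ_1\subset\E^{d-1}$ be non-empty compact convex sets and let $\bM=\conv\big((\bQ_0\times\{0\})\cup(\bQ_1\times\{1\})\big)\subset\E^d$. If $2\le d\le21$, then
\begin{equation}\label{slab-ineq}
W(\bM)\ge W(\bQ_0)+W(\bQ_1),
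\end{equation}
with equality if and only if $\bQ_0=\bQ_1$. For every $d\ge24$ there are $\bQ_0,\bQ_1$ for which (\ref{slab-ineq}) fails.
\end{Theorem}

By (\ref{cut}) below, (\ref{slab-ineq}) is equivalent to the inequality $W(\conv(\bK\cup\mathbf{L}))\ge W(\bK)+W(\mathbf{L})$ for compact convex sets at distance at least $1$. As a statement this goes back to Hadwiger \cite[(2.7)]{Ha75} (we know this reference at second hand), but we are aware of no earlier proof for any $d\ge4$.

We do not decide (\ref{slab-ineq}) for $d=22,23$, and we do not determine $\delta_{\rm sep}(d)$ for $d\ge22$. Our last result shows that the theorem of Kert\'esz does not extend to all dimensions.

\begin{Theorem}\label{high}
For every $d\ge2$, a cube of edge length $1+7/\sqrt d$ in $\E^d$ holds a totally separable packing of more than $1.32^d$ balls of unit diameter. The volume of this cube is less than $e^{7\sqrt d}$, and for $d\ge500$ it is less than the number of balls.
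\end{Theorem}

We use the following standard facts (see \cite{Sch}). The functional $W$ is continuous, is invariant under isometries, and does not depend on the dimension of the ambient space. It satisfies $W(\bK\cup\mathbf{L})+W(\bK\cap\mathbf{L})=W(\bK)+W(\mathbf{L})$ whenever $\bK\cup\mathbf{L}$ is convex. By (\ref{W}) it is strictly increasing under inclusion, it is multiplicative on orthogonal products, and its value on a segment of length $l\ge 0$ is $1+l$.

Section 2 deduces Theorem~\ref{density} from Theorem~\ref{finite}, and Section 3 deduces Theorem~\ref{finite} from Theorem~\ref{slab}. Theorem~\ref{slab} is proved in Section 4, with one elementary computation left to the Appendix, and Theorem~\ref{high} is proved in Section 5.

\section{Proof of Theorem~\ref{density}}

Let the balls have unit diameter. By Theorem~\ref{finite}(ii), at most $(2\lambda)^d$ members of a totally separable packing lie in $[-\lambda,\lambda]^d$. Hence $\delta_{\rm sep}(d)=\kappa_d/2^d$.

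Now consider a totally separable packing of this density which is invariant under a $d$-dimensional lattice $\Lambda$. Call a hyperplane {\it free} if it meets the interior of no ball. If a free hyperplane has unit normal $\bu$, then all its $\Lambda$-translates are free. So the group $\langle\Lambda,\bu\rangle$ is not dense in $\R$. It therefore equals $L\Z$ for some $L>0$, and $\bu/L$ belongs to the dual lattice of $\Lambda$.

The normals of the free hyperplanes span $\E^d$. Otherwise some non-zero vector of $\Lambda$ would be orthogonal to all of them, and no free hyperplane would separate a ball from its translate by this vector.

Choose $d$ free hyperplanes with linearly independent normals. Their $\Lambda$-translates cut $\E^d$ into a $\Lambda$-periodic family of congruent parallelotopes, and each ball lies in exactly one of them. Since the density is $\kappa_d/2^d$, equality holds in Theorem~\ref{finite}(ii) for each of these parallelotopes. So they are rectangular boxes with integer edge lengths, and the centers form a congruent copy of $\Z^d$. This proves Theorem~\ref{density}.

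\begin{Remark}
In \cite{BSS} a packing of translates of $\bB^d$ is called $R$-separable if for each center $\mathbf{c}$ the members contained in $\mathbf{c}+R\bB^d$ form a totally separable packing, and $\delta_{\rm sep}(R,d)$ denotes the largest density of such packings. Let $R>1$ and $2\le d\le21$. By Theorem~\ref{finite}(i), a cube of edge length $s=(R-1)/\sqrt d$ contains at most $(1+s/2)^d$ of the centers. Hence
$$\frac{\kappa_d}{2^d}\le\delta_{\rm sep}(R,d)\le\frac{\kappa_d}{2^d}\left(1+\frac{2\sqrt d}{R-1}\right)^d .$$
\end{Remark}

\section{Proof of Theorem~\ref{finite}}

We prove (i) by induction on $n$. Grids give equality, and the case $n=1$ is trivial. Let $n\ge2$ and $\bK=\conv C$. Take a hyperplane that separates two of the balls and meets the interior of none, and choose coordinates in which it is $\{x_d=\frac12\}$. Then $C$ is the union of two non-empty sets $C_-\subset\{x_d\le0\}$ and $C_+\subset\{x_d\ge1\}$.

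Let $\bK_-$, $\bK_0$, $\bK_+$ be the parts of $\bK$ in $\{x_d\le0\}$, $\{0\le x_d\le1\}$, $\{x_d\ge1\}$, respectively. Let $\bQ_0\times\{0\}$ and $\bQ_1\times\{1\}$ be the sections of $\bK$ at heights $0$ and $1$. They are non-empty, and
\begin{equation}\label{cut}
W(\bK)=W(\bK_-)+W(\bK_+)+\big(W(\bK_0)-W(\bQ_0)-W(\bQ_1)\big).
\end{equation}
Since $\bK_0$ contains the convex hull of the two sections, the last term is non-negative by Theorem~\ref{slab}. By induction, $W(\bK_\pm)\ge W(\conv C_\pm)\ge\card C_\pm$. Thus $W(\bK)\ge n$.

Suppose that $W(\bK)=n$. Then $C_\pm$ are grids, $\bK_\pm=\conv C_\pm$, $\bQ_0=\bQ_1=:\bQ$, and $\bK_0=\bQ\times[0,1]$. The set $\mathbf{F}=\bQ\times\{0\}$ is the face of the box $\bK_-$ on which $x_d$ is largest. So $\bK_-=\mathbf{F}+\sum_i[\mathbf{o},\bw_i]$, where the vectors $\bw_i$ (if there are any) are orthogonal to each other and to $\mathbf{F}$, and have negative last coordinates.

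Fix $\mathbf{q}\in\mathbf{F}$, and let $\mathbf{e}_d$ be the last coordinate vector. The segment from $\mathbf{q}+\bw_i$ to $\mathbf{q}+\mathbf{e}_d$ lies in $\bK$, so it meets $\mathbf{F}$. Hence some convex combination of $\bw_i$ and $\mathbf{e}_d$ is parallel to $\mathbf{F}$. It is also orthogonal to $\mathbf{F}$, so it is zero. Thus there is at most one $\bw_i$, and it is a negative multiple of $\mathbf{e}_d$. This shows that $C_-=C'\times\{-k,\dots,0\}$, where $C'$ is the unique grid with convex hull $\bQ$. In the same way $C_+=C'\times\{1,\dots,l\}$. So $C$ is a grid, and (i) is proved.

For (ii), write $\bP=\{\bx : \alpha_i\le\langle\bx,\bu_i\rangle\le\alpha_i+L_i,\ 1\le i\le d\}$ with unit vectors $\bu_i$, and let $\bv_1,\dots,\bv_d$ be the basis dual to $\bu_1,\dots,\bu_d$. Then $L_i\ge1$, and $C$ lies in
$$\bP'=\{\bx : \alpha_i+\tfrac12\le\langle\bx,\bu_i\rangle\le\alpha_i+L_i-\tfrac12,\ 1\le i\le d\},$$
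which is a translate of $\sum_i(L_i-1)[\mathbf{o},\bv_i]$. For $I\subset\{1,\dots,d\}$ let $D_I$ be the $\card(I)$-dimensional volume of $\sum_{i\in I}[\mathbf{o},\bv_i]$, with $D_\emptyset=1$, and put $D=D_{\{1,\dots,d\}}$. Each $\bv_i$ has distance $1$ from the span of the others, so $D_I\le D$. By (i) and the formula for the intrinsic volumes of a parallelotope,
$$n\le W(\bP')=\sum_ID_I\prod_{i\in I}(L_i-1)\le D\prod_{i=1}^dL_i=\vol_d(\bP).$$
If equality holds, then the term $I=\emptyset$ gives $D=1$. So $|\det(\bu_1,\dots,\bu_d)|=1$, and the $\bu_i$ are orthonormal. Moreover, $C$ is then a grid with convex hull $\bP'$. This proves Theorem~\ref{finite}.

\section{Proof of Theorem~\ref{slab}}

We write $W(\bM)-W(\bQ_0)$ as an integral over the horizontal sections of $\bM$. We then construct a function of the height which runs from $0$ to $W(\bQ_1)$ and whose derivative never exceeds the integrand.

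Put $N=d-1$. Since $W$ does not depend on the ambient space, we may assume that $N\ge2$. For $j\ge1$ let $\omega_j=j\kappa_j$ and $c_j=\omega_j/\kappa_{j-1}$, where $\kappa_0=1$, and let $c_0=0$. For $j\ge 1$ we have
\begin{equation}\label{moments}
\omega_j\int_0^\infty r^{j-1}e^{-\pi r^2}dr=1,\qquad 2\pi\omega_j\int_0^\infty r^{j}e^{-\pi r^2}dr=c_j,\qquad c_{j-1}c_j=2\pi(j-1).
\end{equation}
In particular $c_{j+2}/c_j=(j+1)/j$. As $(j+1)^2(2j-1)<j^2(2j+3)$, the quotient $c_j^2/(2j-1)$ decreases when $j$ is replaced by $j+2$. It tends to $\pi$ by Stirling's formula, so $c_j^2\ge(2j-1)\pi$. Therefore
\begin{equation}\label{ratio}
0\le\frac{c_{j-1}}{c_j}\le\frac{2j-2}{2j-1}\le\frac{38}{39}\qquad(1\le j\le20).
\end{equation}

For real $x$ and $a$ define
$$F(x)=\int_{-\infty}^xe^{-\pi s^2}ds,\qquad \Psi(x)=e^{-\pi x^2}+2\pi xF(x)=2\pi\int_{-\infty}^x(x-s)e^{-\pi s^2}ds,$$
$$\beta_j(a)=\omega_j\int_0^\infty\Psi\Big(\frac{ra}{c_j}\Big)r^{j-1}e^{-\pi r^2}dr\qquad(j\ge1).$$
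We have $\Psi>0$, $\Psi(x)-\Psi(-x)=2\pi x$ and $\Psi(x)-x\Psi'(x)=e^{-\pi x^2}$. By (\ref{moments}), the smooth functions $\beta_j$ therefore satisfy
\begin{equation}\label{beta}
\beta_j(a)-a=\beta_j(-a)>0,\qquad \beta_j(a)-a\beta_j'(a)=\Big(1+\frac{a^2}{c_j^2}\Big)^{-j/2},
\end{equation}
and consequently
\begin{equation}\label{taylor}
\beta_j(a)=1+\frac a2+\frac{ja^2}{2c_j^2}+O(a^3)\qquad(a\to0).
\end{equation}

Assume for now that $\bQ_0$ and $\bQ_1$ are $N$-dimensional and have $C^\infty$ boundaries of positive Gauss curvature. The section of $\bM$ at height $t\in[0,1]$ is $\bQ_t\times\{t\}$, where $\bQ_t=(1-t)\bQ_0+t\bQ_1$. The support function of $\bQ_t$ on the unit sphere $\mathbb{S}^{N-1}$ is $h_t=h_0+t\varphi$, where $\varphi=h_1-h_0$.

Let $R_t=\nabla^2h_t+h_t\,{\rm Id}$, where $\nabla$ is the covariant derivative of the sphere. This is a positive definite form whose $N-1$ eigenvalues are the principal radii of curvature of $\bQ_t$. Write $\sigma_k(R_t)$ for their $k$th elementary symmetric function, and define measures on $\mathbb{S}^{N-1}$ by
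$$d\mu_{j,t}=\frac1{\omega_j}\sigma_{N-j}(R_t)\,d\bu\quad(1\le j\le N),\qquad \mu_{N+1,t}=0,$$
where $d\bu$ is the spherical Lebesgue measure. We recall from \cite[Sections 2.5 and 5.3]{Sch} that
\begin{equation}\label{mass}
\mu_{j,t}(\mathbb{S}^{N-1})=V_{N-j}(\bQ_t)\quad(1\le j\le N),\qquad \frac{d}{dt}V_N(\bQ_t)=c_1\int\varphi\,d\mu_{1,t}.
\end{equation}
A point $\by\in\E^N\setminus\bQ_t$ is determined by $r=\dist(\by,\bQ_t)$ and by the outer unit normal $\bu$ at the point of $\bQ_t$ nearest to $\by$. In these coordinates
\begin{equation}\label{steiner}
d\by=\det(R_t+r\,{\rm Id})\,dr\,d\bu=\sum_{j=1}^N\omega_jr^{j-1}\,dr\,d\mu_{j,t}(\bu).
\end{equation}

The first lemma is an exact form of Hadwiger's estimate $W(\bM)\ge\frac12(W(\bQ_0)+W(\bQ_1))+\int_0^1W(\bQ_t)\,dt$ from \cite{Ha75}. It holds for all $N\ge2$.

\begin{Lemma}\label{sections}
$$W(\bM)-W(\bQ_0)=\int_0^1\Big(V_N(\bQ_t)+\sum_{j=1}^N\int\beta_j(c_j\varphi)\,d\mu_{j,t}\Big)dt .$$
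\end{Lemma}

\begin{proof}
Fix $\by\in\E^N$, and put $U(t)=\frac12\dist(\by,\bQ_t)^2$ and $f=e^{-2\pi U}$. We have
$$\dist(\by,\bQ_t)=\max\big\{0,\ \max_{\bu}(\langle\by,\bu\rangle-h_0(\bu)-t\varphi(\bu))\big\},$$
and the maximizing $\bu$ is unique when the distance is positive. Hence $U$ is convex and continuously differentiable on $[0,1]$. Its derivative $\eta=U'$ is $0$ if $\by\in\bQ_t$, and is $-r\varphi(\bu)$ otherwise.

For real $s$,
$$\dist((\by,s),\bM)^2=\min_{0\le t\le1}\big(2U(t)+(s-t)^2\big).$$
The minimum is attained at $t=0$ if $s\le\eta(0)$, at $t=1$ if $s\ge1+\eta(1)$, and at the unique solution of $s=t+\eta(t)$ otherwise. So
$$\int_{\R}e^{-\pi\dist((\by,s),\bM)^2}ds=f(0)F(\eta(0))+f(1)F(-\eta(1))+\int_0^1fe^{-\pi\eta^2}(dt+d\eta),$$
where $d\eta$ is the Stieltjes measure of the continuous non-decreasing function $\eta$. We have $F(x)+F(-x)=1$ and
$$d\big(fF(-\eta)\big)=-2\pi\eta fF(-\eta)\,dt-fe^{-\pi\eta^2}d\eta .$$
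Therefore
$$\int_{\R}e^{-\pi\dist((\by,s),\bM)^2}ds=f(0)+\int_0^1f(t)\Psi(-\eta(t))\,dt .$$
Integrate this over $\by$. By (\ref{W}), the left side gives $W(\bM)$ and the term $f(0)$ gives $W(\bQ_0)$. In the last integral, for fixed $t$, the points of $\bQ_t$ contribute $V_N(\bQ_t)$. By (\ref{steiner}), the other points contribute $\sum_j\int\beta_j(c_j\varphi)\,d\mu_{j,t}$.
\end{proof}

\begin{Lemma}\label{evolution}
Let $q(t,p)$ be a function on $[0,1]\times\R$ that is non-decreasing in $p$, and suppose that $q$ and $\partial_tq$ are continuous. Then for $1\le j\le N$,
$$\frac d{dt}\int q(t,\varphi)\,d\mu_{j,t}\le\int\partial_tq(t,\varphi)\,d\mu_{j,t}+c_{j+1}\int\varphi\,q(t,\varphi)\,d\mu_{j+1,t}.$$
\end{Lemma}

\begin{proof}
For $j=N$ equality holds, because $\mu_{N,t}$ does not depend on $t$. Let $k=N-j\ge1$, and let $T=\partial\sigma_k/\partial R$, evaluated at $R_t$. In an eigenbasis of $R_t$ the tensor $T$ is diagonal, and its $i$th entry is $\sigma_{k-1}$ of the eigenvalues other than the $i$th. So $T$ is positive definite, and its trace is $(N-k)\sigma_{k-1}(R_t)=j\sigma_{k-1}(R_t)$. Moreover, $T$ is divergence-free. This is the standard consequence of the symmetry of $\nabla R_t$ in all three indices; see for instance \cite{CY}. Thus
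$$\partial_t\sigma_k(R_t)=\langle T,\nabla^2\varphi+\varphi\,{\rm Id}\rangle={\rm div}(T\nabla\varphi)+j\varphi\,\sigma_{k-1}(R_t).$$
If $\chi$ is smooth and non-decreasing, then
$$\int\chi(\varphi)\,{\rm div}(T\nabla\varphi)\,d\bu=-\int\chi'(\varphi)\langle T\nabla\varphi,\nabla\varphi\rangle\,d\bu\le0 .$$
By uniform approximation the left side is also non-positive for $\chi=q(t,\cdot)$. Since $j\omega_{j+1}/\omega_j=c_{j+1}$, the lemma follows.
\end{proof}

The restriction on the dimension enters through (\ref{ratio}) and the next lemma.

\begin{Lemma}\label{weight}
There are continuous functions $g:[0,1]\times\R\to[0,1]$ and $B:\R\to\R$, with $\partial_tg$ continuous, that have the following properties.
\begin{itemize}
\item[(a)] $g(t,a)$ is non-decreasing in $a$, and $g(0,a)=0$, $g(1,a)=1$, $g(t,0)=t$.
\item[(b)] $\partial_tg(t,a)+a\,g(t,\varrho a)\le B(a)$ for all $t$, all $a$ and all $0\le\varrho\le\frac{38}{39}$.
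\item[(c)] For $1\le j\le20$ we have $B(0)=\beta_j(0)=1$, and $B(a)<\beta_j(a)$ if $a\ne0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $m=40$ and write $x_+=\max\{x,0\}$. For $\gamma\ge0$ consider the probability density
$$\psi(t)=B\,(1-\gamma t)_+^m\qquad(0\le t\le1),$$
where $B=\psi(0)\ge1$ is the normalizing constant. Put $A=\psi(1)\le1$ and $a=B-A$. As $\gamma$ grows, $B$ increases strictly and $A$ does not increase. The condition $\int_0^1\psi=1$ gives $(m+1)\gamma=B-(1-\gamma)A$, that is,
\begin{equation}\label{norm}
a=\gamma(m+1-A).
\end{equation}
So $\gamma\mapsto a$ is an increasing homeomorphism of $[0,\infty)$. From now on we regard $\gamma$, $A$, $B$ and $\psi$ as functions of $a$. For $a\ge0$ define
$$g(t,a)=\int_0^t\psi(s)\,ds,\qquad g(t,-a)=1-g(1-t,a),\qquad B(-a)=B(a)-a .$$

The continuity assertions are clear. If $\gamma^*<\gamma$, then $(1-\gamma t)_+/(1-\gamma^*t)$ is non-increasing in $t$ as long as $\gamma^*t<1$. So the difference of the two densities changes sign only once, from positive to negative. Hence $g$ is non-decreasing in $a$, and (a) follows.

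Statements (b) and (c) are trivial for $a=0$. For $-a<0$ they follow from the same statements for $a>0$, by (\ref{beta}) and the identity
$$\partial_tg(t,-a)-a\,g(t,-\varrho a)=(\partial_tg)(1-t,a)+a\,g(1-t,\varrho a)-a .$$
So let $a>0$. If $\gamma\ge1$, that is, if $a\ge m+1$, then $A=0$ and $B=a$. If $0<\gamma<1$, write $1-\gamma=e^{-2z/m}$ with $z>0$. Then $A/B=e^{-2z}$, and $(m+1-B)/(m+1-A)=e^{-2z/m}$ by (\ref{norm}). These relations say that $\coth z=(A+B)/a$ and $\coth(z/m)=(2m+2-A-B)/a$. Hence
\begin{equation}\label{param}
\frac Ba=\frac{1+\coth z}2,\qquad \frac1a=\frac{\coth z+\coth(z/m)}{2(m+1)},
\end{equation}
and
\begin{equation}\label{sinh}
\frac{1}{\sinh^2z}=\frac{4AB}{a^2},\qquad \frac1{\sinh^2(z/m)}=\frac{4(m+1-A)(m+1-B)}{a^2}.
\end{equation}

\begin{Sublemma}\label{sub-b}
Statement (b) holds for $a>0$.
\end{Sublemma}

\begin{proof}
By (a) it suffices to take $\varrho=\frac{38}{39}=1-\frac1{m-1}$. Put
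$$\Gamma=B-aB'=A-aA'=\frac{d(B/a)}{d(1/a)},$$
where primes denote derivatives in $a$. For $a<m+1$, (\ref{param}) and (\ref{sinh}) give
$$\Gamma=(m+1)\left(1+\frac{\sinh^2z}{m\sinh^2(z/m)}\right)^{-1}=\frac{mAB}{m-(1-A)(B-1)} .$$
Since $\sinh z\ge m\sinh(z/m)$, the first expression shows that $0\le\Gamma\le1$. The second then gives
$$\Gamma=AB+\frac{\Gamma(1-A)(B-1)}m\le AB+\frac{(1-A)B}m .$$
Both bounds also hold for $a>m+1$, where $\Gamma=0$. They can be rewritten as
$$\Big(\frac{1-A}a\Big)'=\frac{\Gamma-1}{a^2}\le0,\qquad (\log B)'\ge\frac{m-1}m\cdot\frac{1-A}a .$$
Let $B^*$ and $\gamma^*<\gamma$ be the values of $B$ and $\gamma$ at $\varrho a$. We integrate $(\log B)'$ over $[\varrho a,a]$, an interval of length $a/(m-1)$, and use (\ref{norm}) to get
\begin{equation}\label{start}
\log\frac B{B^*}\ge\frac{1-A}m>\log\Big(1+\frac{1-A}m\Big)=\log\frac a{m\gamma}.
\end{equation}

We must show that $H(t)=B-\psi(t)-a\,g(t,\varrho a)$ is non-negative on $[0,1]$. We have $H(0)=H(1)=0$ and
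$$\frac{dH}{dt}=m\gamma B(1-\gamma t)_+^{m-1}-aB^*(1-\gamma^*t)_+^m .$$
For $\gamma t\ge1$ this is non-positive. For $\gamma t<1$ it has the sign of
$$(m\gamma B)^{1/m}(1-\gamma t)^{(m-1)/m}-(aB^*)^{1/m}(1-\gamma^*t),$$
which is concave in $t$, and is positive at $t=0$ by (\ref{start}). So $H$ first increases and afterwards does not increase. Hence $H\ge0$.
\end{proof}

\begin{Sublemma}\label{sub-c}
Statement (c) holds for $a>0$.
\end{Sublemma}

\begin{proof}
For $a\ge m+1$ we have $B(a)=a<\beta_j(a)$ by (\ref{beta}). For $a<m+1$ we use the parameter $z$, and put
\begin{equation}\label{xG}
x=\frac{2(m+1)}{\coth z+m/z},\qquad G=\frac1{m+1}\Big(1+\frac{m\sinh^2z}{z^2}\Big).
\end{equation}
As $z$ runs over $(0,\infty)$, $x$ increases from $0$ to $2(m+1)$, and $d(1/x)=\frac12G\,d(\coth z)$. Since $\coth(z/m)>m/z$, we have $a<x$. By (\ref{beta}) the function $\beta_j(a)/a$ is decreasing for $a>0$. So, in view of (\ref{param}), it suffices to prove that
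$$\Delta=\frac{\beta_j(x)}x-\frac{1+\coth z}2$$
is positive.

As $z\to0$ we have $1/x=1/(2z)+O(z)$, so $\Delta\to0$ by (\ref{taylor}). As $z\to\infty$, $\Delta$ tends to $\beta_j(2m+2)/(2m+2)-1$, which is positive. By (\ref{beta}),
$$\frac{d\Delta}{dx}=\frac1{x^2}\left(\frac1G-\Big(1+\frac{x^2}{c_j^2}\Big)^{-j/2}\right),$$
and this has the sign of $1+x^2/c_j^2-G^{2/j}$.

We show in the Appendix that $G^{1/10}$ is a strictly convex function of $x^2$. As $j\le20$, the same is true of $G^{2/j}=(G^{1/10})^{20/j}$. So $1+x^2/c_j^2-G^{2/j}$ is strictly concave in $x^2$, and it tends to $0$ as $x\to0$. It therefore has at most one positive zero, at which it passes from positive to negative values. Thus $\Delta$ is either strictly monotone, or strictly increasing and then strictly decreasing. Together with the two limits, this gives $\Delta>0$.
\end{proof}

Sublemmas~\ref{sub-b} and \ref{sub-c} complete the proof of Lemma~\ref{weight}.
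\end{proof}

Now let $N\le20$, and put
$$E(t)=t\,V_N(\bQ_t)+\sum_{j=1}^N\int g(t,c_j\varphi)\,d\mu_{j,t}.$$
By (\ref{mass}) and Lemma~\ref{weight}(a), $E(0)=0$ and $E(1)=W(\bQ_1)$. We differentiate $E$ using (\ref{mass}) and Lemma~\ref{evolution}, and note that $t=g(t,c_0\varphi)$. With (\ref{ratio}) and Lemma~\ref{weight}(b) this gives
\begin{align*}
E'(t)&\le V_N(\bQ_t)+\sum_{j=1}^N\int\Big(\partial_tg(t,c_j\varphi)+c_j\varphi\,g(t,c_{j-1}\varphi)\Big)d\mu_{j,t}\\
&\le V_N(\bQ_t)+\sum_{j=1}^N\int B(c_j\varphi)\,d\mu_{j,t}.
\end{align*}
Integrate over $[0,1]$ and compare with Lemma~\ref{sections}. All the differences $\beta_j-B$ are non-negative by Lemma~\ref{weight}(c). Keeping only the one with $j=N$, we obtain
\begin{equation}\label{deficit}
W(\bM)-W(\bQ_0)-W(\bQ_1)\ge\frac1{\omega_N}\int_{\mathbb{S}^{N-1}}(\beta_N-B)\big(c_N(h_1(\bu)-h_0(\bu))\big)\,d\bu .
\end{equation}

Both sides of (\ref{deficit}) are continuous in $\bQ_0$ and $\bQ_1$ with respect to the Hausdorff metric. So by approximation (\ref{deficit}) holds for all non-empty compact convex sets. By Lemma~\ref{weight}(c) the right side is positive unless $h_0=h_1$. If $h_0=h_1$, then $\bM=\bQ_0\times[0,1]$ and $W(\bM)=2W(\bQ_0)$. This proves the first part of Theorem~\ref{slab}.

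Finally, let $N\ge23$, $\bQ_0=\{\mathbf{o}\}$ and $\bQ_1=p\bB^N$ with $p>0$. Apply Lemma~\ref{sections} to the balls $\varepsilon\bB^N$ and $(\varepsilon+p)\bB^N$, for which $\varphi=p$, and let $\varepsilon\to0$. We have $V_1(\bB^N)=c_N$ and $V_2(\bB^N)=\frac12c_{N-1}c_N=\pi(N-1)$. So by (\ref{taylor}),
\begin{align*}
W(\bM)-W(\bQ_0)&=\Big(1+\frac{c_Np}2+\frac{Np^2}2\Big)+\Big(1+\frac{c_{N-1}p}2\Big)\frac{c_Np}2+\frac{\pi(N-1)p^2}3+O(p^3),\\
W(\bQ_1)&=1+c_Np+\pi(N-1)p^2+O(p^3).
\end{align*}
The difference is $\frac16\big(3N-\pi(N-1)\big)p^2+O(p^3)$. As $22\pi>69$, this is negative for small $p$. The proof of Theorem~\ref{slab} is complete.

\section{Proof of Theorem~\ref{high}}

We use the greedy construction of Gilbert and Varshamov. Let $X\subset\{-1,1\}^d$ be maximal, under inclusion, among the sets in which any two points differ in more than $d/7$ coordinates. The Hamming balls of radius $d/7$ about the points of $X$ cover $\{-1,1\}^d$. Each of them has
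$$\sum_{i\le d/7}\binom di\le6^{d/7}\sum_{i=0}^d\binom di6^{-i}=\big(7\cdot6^{-6/7}\big)^d$$
points. So $\card X\ge\big(\frac27\cdot6^{6/7}\big)^d=(1.327\ldots)^d$.

For each $\bx\in X$ put $\bu_\bx=\bx/\sqrt d$, and take the ball of unit diameter with center $\mathbf{c}_\bx=\frac72\bu_\bx$. We have $\langle\mathbf{c}_\bx,\bu_\bx\rangle=\frac72$, while $\langle\mathbf{c}_\by,\bu_\bx\rangle<\frac72\big(1-\frac27\big)=\frac52$ for every other $\by\in X$. Hence the hyperplane $\langle\,\cdot\,,\bu_\bx\rangle=3$ separates the ball centered at $\mathbf{c}_\bx$ from all the others. So the balls form a totally separable packing.

Every coordinate of every center is $\pm7/(2\sqrt d)$, so the balls lie in a cube of edge length $1+7/\sqrt d$. This length is less than $e^{7/\sqrt d}$, and for $d\ge500$ it is less than $1.32$. This proves Theorem~\ref{high}.

\begin{Remark}
The proof of Theorem~\ref{finite} uses only that the balls can be isolated by successive hyperplane cuts, each of which avoids the interiors of the balls in the piece being cut. Tile $\E^d$ by the cubes of Theorem~\ref{high}, face to face. The resulting packing can be cut up in this way, and for $d\ge500$ it is denser than the cubic lattice packing. So if $\delta_{\rm sep}(d)=\kappa_d/2^d$ for all $d$, then a proof must use that the separating hyperplanes avoid the whole infinite packing.
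\end{Remark}

\section{Appendix}

Let $x$ and $G$ be the functions of $z>0$ given by (\ref{xG}) with $m=40$. We prove that $G^{1/10}$ is a strictly convex function of $x^2$. Put
$$v=z\coth z-1,\qquad w=1-\frac{z^2}{\sinh^2z},\qquad {\cal D}=z\frac d{dz}.$$
Then ${\cal D}v=v+w$ and ${\cal D}w=2v(1-w)$. As $z$ grows, $v$ increases from $0$ to $\infty$ and $w$ increases from $0$ to $1$. We have
$$x=\frac{82z}{41+v},\qquad G=\frac{41-w}{41(1-w)},\qquad {\cal D}\log x=\frac{41-w}{41+v},\qquad {\cal D}\log G=\frac{80v}{41-w}.$$
It follows that
$$S:=\frac{d\,G^{1/10}}{d(x^2)}=\frac{4G^{1/10}\,v(41+v)}{x^2(41-w)^2},\qquad {\cal D}\log S=\frac wv-1+\frac{3(v+w)}{41+v}+\frac{4v(3-w)}{41-w}.$$
We need ${\cal D}\log S>0$. Replace the denominator $41-w$ by the larger number $41+v$, and multiply by $v(41+v)$. We see that it suffices to prove
\begin{equation}\label{poly}
P(v,w):=w(41+4v-4v^2)-v(41-14v)>0 .
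\end{equation}

As a function of $v$, $w$ satisfies $dw/dv=2v(1-w)/(v+w)$ for $v>0$, with $w(0)=0$. The right side of this equation is decreasing in $w>0$. The polynomial $w_1=v-\frac25v^2+\frac3{50}v^3$ is positive for $v>0$ and satisfies
$$2v(1-w_1)-(v+w_1)\frac{dw_1}{dv}=\frac{3v^3(50-9v^2)}{2500}>0\qquad(0<v\le2).$$
So on $(0,2]$ the difference $w-w_1$ has positive derivative wherever it is negative. Since it vanishes at $v=0$, we get $w\ge w_1$ on $[0,2]$.

Let $0<v\le2$ and $s=v-1$. Then $41+4v-4v^2>0$ and $s\le1$, so
$$P(v,w)\ge P(v,w_1)=\frac{v^2}{50}\big(3-9s+56s^2-12s^3\big)\ge\frac{v^2}{50}\big(3-9s+44s^2\big)>0 .$$

Let $v\ge2$. Then $1>w\ge w_1(2)=\frac{22}{25}>\frac78$. The function $P$ is affine in $w$, and the two quadratics
$$P(v,1)=10v^2-37v+41,\qquad 8P\big(v,\tfrac78\big)=84v^2-300v+287$$
have negative discriminants. So (\ref{poly}) holds in this case too, and the proof is complete.

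\end{document}
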